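\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\quad}

\begin{document}

\title[Observable sets in the plane]{Observable sets for higher-order Schr\"odinger equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the observable sets of the equation $i\partial_tu=(-\Delta)^su$ on $\R^2$ for every real $s>1$. A measurable set is observable at some time, or equivalently at every time, exactly when it is thick. No regularity or periodicity of the set is assumed, and no derivatives are lost. The statement is false for $s<1$. It follows from a Logvinenko--Sereda inequality for annuli of radius $R$ and width $R^{-1-\eps}$, with a constant independent of $R$. For the Schr\"odinger equation with a bounded potential, the same inequality gives observability at every time from any set that is thick at the scale $\langle x\rangle^{-\alpha}$, however small $\alpha>0$ and the density are. The endpoint $s=1$ with a fixed scale is not settled.
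\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Problem and background}
Let $H$ be a self-adjoint operator on $L^2(\R^2)$. Our examples are $H_s=(-\Delta)^s$ and $-\Delta+V$. A measurable set $E\subset\R^2$ is \emph{observable at time $T$} if there is $C<\infty$ with
\begin{equation}\label{eq:obs}
 \norm f_2^2\le C\int_0^T\norm{\e^{-itH}f}_{L^2(E)}^2\dd t,\qquad f\in L^2(\R^2).
\end{equation}
By duality, this is exact controllability in time $T$ with $L^2$ controls supported in $E$.

\begin{definition}
Let $L>0$ and $0<\gamma\le1$. The set $E$ is \emph{$(L,\gamma)$-thick} if $|E\cap(x+[0,L]^2)|\ge\gamma L^2$ for all $x\in\R^2$. It is \emph{thick} if this holds for some $L$ and $\gamma$.
\end{definition}

For the heat equation, thickness characterizes observable sets in every dimension \cite{EV,WWZZ}. The corresponding problem for dispersive equations on the whole space belongs to the questions raised by Wang \cite{Wang26}, and it is well understood on the line. There thickness characterizes observability for the free and fractional Schr\"odinger equations \cite{HWW22,MPS} and for bounded continuous potentials \cite{SSY}. Chen--Liu--Liu \cite{CLL}, answering a question from \cite{HWW26}, obtained the same characterization for the potential $|x|$, and Y.~Wang \cite{YW} treated the other powers up to the quadratic one. These proofs use that the solutions of a given energy form, locally, a space of bounded dimension.

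In the plane this is no longer so, since a whole circle of frequencies has the same energy. Thickness is still necessary \cite{HWW22,MPS}. The published sufficient conditions all add further structure:
\begin{itemize}
\item the geometric control condition or a weakening of it, together with some uniform regularity of the set \cite{BJ,GJM,GK};
\item periodicity \cite{Wun,Tau,LBM23};
\item a complement of finite measure \cite{WWZ};
\item thickness at the scale $|x|^{-\alpha}$, with $\alpha\ge1$ and a sufficiently large density \cite{LBY}.
\end{itemize}
We are not aware of a characterization of the \emph{measurable} observable sets for any of the operators $H_s$ on $\R^d$ with $d\ge2$. This paper gives one for $d=2$ and all $s>1$.

\subsection{Main results}
\begin{theorem}\label{thm:main}
Let $s>1$, let $H=(-\Delta)^s$ on $L^2(\R^2)$, and let $E\subset\R^2$ be measurable. The following are equivalent:
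\begin{enumerate}
\item $E$ is thick;
\item $E$ is observable at every time $T>0$;
\item $E$ is observable at some time $T>0$.
\end{enumerate}
If $E$ is $(L,\gamma)$-thick, the constant in \eqref{eq:obs} depends only on $s,T,L,\gamma$.
\end{theorem}

This includes the biharmonic equation $i\partial_tu=\Delta^2u$. The minimal observation time is therefore either $0$ or $+\infty$. The source of Theorem~\ref{thm:main} is the following inequality for the Laplacian itself. Put
\[
 \mathcal A_{R,\eps}=\{\xi\in\R^2:\ \bigl||\xi|-R\bigr|\le R^{-1-\eps}\}.
\]

\begin{theorem}\label{thm:annulus}
Let $0<\eps\le1$. There is $C=C(\eps,L,\gamma)$ such that
\begin{equation}\label{eq:annulus}
 \norm v_2\le C\norm v_{L^2(E)}
\end{equation}
for every $(L,\gamma)$-thick set $E$, every $R\ge1$, and every $v\in L^2(\R^2)$ whose Fourier transform is supported in $\mathcal A_{R,\eps}$.
\end{theorem}

The Logvinenko--Sereda theorem gives \eqref{eq:annulus} with the constant $\e^{CR}$. The point is that the constant does not depend on $R$. Both theorems are sharp up to the endpoint: \eqref{eq:annulus} fails for the width $R^{-1+\eps}$, and Theorem~\ref{thm:main} fails for every $0<s<1$ (Example~\ref{ex:strips}).

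For the usual Schr\"odinger equation we obtain the following.

\begin{theorem}\label{thm:schr}
Let $V\in L^\infty(\R^2;\R)$ and $H=-\Delta+V$. Suppose that for some $\alpha,L,\gamma>0$,
\begin{equation}\label{eq:decaying}
 |E\cap B(x,L\langle x\rangle^{-\alpha})|\ge\gamma\,|B(x,L\langle x\rangle^{-\alpha})|\qquad(x\in\R^2).
\end{equation}
Then $E$ is observable at every time $T>0$.
\end{theorem}

Le Balc'h--Yu \cite[Theorems 1.2 and 1.3]{LBY} proved this for the free equation in every dimension, when $\alpha>1$ and $\gamma$ is sufficiently large. For $\alpha=1$ they obtained observability at some time. In the plane, Theorem~\ref{thm:schr} removes both restrictions.

Two questions are \emph{not} answered here. One is the endpoint $s=1$ of Theorem~\ref{thm:main}, which corresponds to $\eps=0$ in Theorem~\ref{thm:annulus} and to $\alpha=0$ in Theorem~\ref{thm:schr}. The other is the case of dimension $d\ge3$.

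\subsection{Strategy and comparison with related work}
\subsubsection{From long arcs to short arcs}
The set $E$ may oscillate at the wavelength of $v$. So $\ind_E$ cannot be replaced by a smooth function, and we do not use propagation of singularities as in \cite{GK}. We prove instead that if $v$ is small on $E$, then so are, on average, its pieces with frequencies in arcs that are shorter by a fixed power of $R$. After $O(1/\eps)$ steps the arcs have unit length, and the Logvinenko--Sereda theorem applies.

\subsubsection{Gaussian multipliers and a separating kernel}
Along any line, $v$ extends holomorphically to a half-plane. Jensen's inequality then transfers smallness from $v$ to its Gaussian frequency localizations, at any center and any scale. We choose a bounded number of Gaussians, adapted to the local frequency distribution of $v$, which separate most pairs of frequencies. A polynomial in these Gaussians removes the interaction between distant frequencies in $|v|^2$.

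Jensen's inequality is a classical route to the Logvinenko--Sereda theorem \cite{HJ}. Restriction to lines is used for annuli in \cite{GJM}, and holomorphic extension in time is used on tori by Burq--Zhu \cite{BZhu}.

\subsubsection{A local $L^4$ estimate without loss}
The errors are controlled by the $L^4$ orthogonality of Fefferman and C\'ordoba \cite{Fef,Cor}. Nazarov \cite{Naz} used the analogous property of lacunary series to pass to measurable sets, and Burq--Zhu \cite{BZhu} showed the role of uniform integrability on tori. We need an $L^4$ bound relative to the \emph{local} mass, in which even a factor $\log R$ is not allowed. We prove it by a self-improving inequality for the best constant. The splitting according to the size of the local mass is in the spirit of the pruning in \cite{GMW}.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:local} proves the local $L^4$ estimate, and Section~\ref{sec:global} proves Theorem~\ref{thm:annulus}. The two directions of Theorem~\ref{thm:main} are in Sections~\ref{sec:time} and~\ref{sec:nec}. Section~\ref{sec:cons} contains Theorem~\ref{thm:schr}, a resolvent estimate and the example.

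\section{Preliminary facts}\label{sec:prelim}
\subsection{Conventions}
The \emph{spectrum} of a function is the support of its Fourier transform. The symbols $\lesssim$, $\approx$ and $O(\cdot)$ hide absolute constants. Other dependences are shown, as in $C_\eps$. We may assume that $E$ is a Borel set.

We use Kovrijkine's form of the Logvinenko--Sereda theorem \cite{Kov}. If $E$ is $(L,\gamma)$-thick and the spectrum of $f$ lies in a disc of radius $r$, with any center, then
\begin{equation}\label{eq:LS}
 \norm f_2\le C\e^{Cr}\norm f_{L^2(E)},\qquad C=C(L,\gamma).
\end{equation}

In Sections~\ref{sec:prelim}--\ref{sec:global} we fix $0<\eps\le1$, take $R$ large, and set
\[
 \Lambda=R^{\eps/2}.
\]
Thus $\mathcal A_{R,\eps}$ has half-width $(R\Lambda^2)^{-1}$. The letter $v$ denotes an $L^2$ function with spectrum in $\mathcal A_{R,\eps}$. An \emph{arc} $\sigma$ is an arc of the circle $|\xi|=R$, and $|\sigma|$ is its length. Unless stated otherwise, $|\sigma|\le R/10$. Let $S_\sigma$ be the part of $\mathcal A_{R,\eps}$ with directions in $\sigma$, and define $\widehat{v_\sigma}=\ind_{S_\sigma}\widehat v$.

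\subsection{Rectangles and weights}
Let $Q(\sigma,\ell)$ be the rectangle centered at $0$ with side $\ell$ in the tangent direction, and side $\ell R/|\sigma|$ in the normal direction, at the midpoint of $\sigma$. The normals of $\sigma$ differ by an angle at most $|\sigma|/R$. Hence, for $\tau\subset\sigma$ and $K\ge1$,
\begin{equation}\label{eq:incl}
 Q(\sigma,\ell)\subset CQ(\tau,\ell),\qquad
 Q(\tau,\ell)\subset CQ(\sigma,K\ell)\quad\text{if }|\sigma|\le2K|\tau|,
\end{equation}
with $C$ absolute.

Fix an even Schwartz function $\psi\ge0$, positive on $[-\frac12,\frac12]^2$, with $\int\psi=1$ and spectrum in $B(0,\frac1{100})$. For a rectangle $Q$ centered at $0$, let $A_Q$ be a linear map taking $[-\frac12,\frac12]^2$ onto $Q$. Put
\[
 \langle x\rangle_Q=1+|A_Q^{-1}x|,\qquad \psi_Q=\psi\circ A_Q^{-1},\qquad Q^*=(A_Q^{\mathsf T})^{-1}B(0,\tfrac1{100}).
\]
Then $\psi_Q$ has spectrum in $Q^*$. If $\ell|\sigma|\ge1$, $\xi\in S_\sigma$ and $y\in Q(\sigma,\ell)^*$, then
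\begin{equation}\label{eq:fatten}
 |y|\le\frac1{100\ell},\qquad \frac{|y\cdot\xi|+|y|^2}{R}\lesssim\frac{|\sigma|}{\ell R}.
\end{equation}
So adding $y$ changes $|\xi|$ by $O(|\sigma|/(\ell R))$.

A function $W>0$ is \emph{$Q$-moderate} if $W(x+y)\le C\langle y\rangle_Q^CW(x)$ for all $x,y$. The constant $C$ will always be absolute. Arbitrary sums, and products and quotients of boundedly many $Q$-moderate functions, are $Q$-moderate. If $Q\subset CQ'$, every $Q'$-moderate function is $Q$-moderate. For $Q$-moderate $W$,
\begin{equation}\label{eq:smooth}
 W\approx|Q|^{-1}W*\psi_Q\approx|Q|^{-1}W*\psi_Q^2 .
\end{equation}
Tile the plane by translates $Q_\nu=x_\nu+Q$, and define the norm
\[
 [F]_Q=\sum_\nu|Q|^{1/2}\norm F_{L^2(Q_\nu)}.
\]

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item If $W$ is $Q$-moderate, then $[F]_Q^2\lesssim\int W\int|F|^2/W$. In particular $[W]_Q\lesssim\int W$.
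\item If $0<[F]_Q<\infty$, there is a $Q$-moderate $W$ with $\int W+\int|F|^2/W\lesssim[F]_Q$.
\item If $Q\subset CQ'$, then $[F(\cdot-y)]_Q\lesssim[F]_{Q'}$ for all $y$.
\item Let finitely many $f_i\in L^2$ have spectra in sets $S_i$, and suppose that no point lies in more than $N$ of the sets $S_i+Q^*$. Then, for $Q$-moderate $W$,
\[
 \int W\Bigl|\sum_if_i\Bigr|^2\lesssim N\sum_i\int W|f_i|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the Cauchy--Schwarz inequality, since $W\approx W(x_\nu)$ on $Q_\nu$. For (2), take $W(x)=\sum_\nu|Q|^{-1/2}\norm F_{L^2(Q_\nu)}\langle x-x_\nu\rangle_Q^{-10}$. For (3), apply (2) with $Q'$, translate $W$, and apply (1) with $Q$. For (4), \eqref{eq:smooth} gives
\[
 \int W|F|^2\approx|Q|^{-1}\int W(y)\norm{\psi_Q(\cdot-y)F}_2^2\dd y .
\]
The function $\psi_Q(\cdot-y)f_i$ has spectrum in $S_i+Q^*$, so Plancherel's theorem applies.
\end{proof}

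Curvature enters through the next lemma.

\begin{lemma}\label{lem:geom}
Let $\sigma$ be an arc with $|\sigma|\le R/5$, and let $0<h\le R/2$. Let $\Sigma$ be the set of $\xi$ with direction in $\sigma$ and $\bigl||\xi|-R\bigr|\le h$. For $k\ne0$, the set $\Sigma\cap(\Sigma+k)$ has diameter $O(Rh/|k|)$.
\end{lemma}
\begin{proof}
Let $\xi,\xi'$ belong to this set, and put $y=\xi-\xi'$. We have
\[
 2k\cdot\xi-|k|^2=|\xi|^2-|\xi-k|^2=O(Rh),
\]
and the same for $\xi'$. Hence $|k\cdot y|\lesssim Rh$. Both $k$ and $y$ are within $2h$ of chords of $\sigma$. If $|k|,|y|\ge100h$, both make an angle at most $1/4$ with the tangent line at the midpoint of $\sigma$. Then $|k\cdot y|\ge|k||y|/2$, which gives the claim. Otherwise the claim follows from $|k|,|y|\lesssim R$.
\end{proof}

\subsection{Jensen's inequality along lines}
Let $P_t(y)=\frac1\pi\frac t{t^2+y^2}$ be the Poisson kernel.

\begin{lemma}\label{lem:jensen}
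Let $f\in L^2(\R^2)$ have spectrum in $\{|\xi|\le R'\}$. Let $\omega$ be a unit vector, $t>0$ and $0<\vartheta<1$. Define
\[
 \widehat g(\xi)=\e^{-t(R'-\omega\cdot\xi)}\widehat f(\xi),\qquad p(x)=\int_\R\ind_E(x-y\omega)P_t(y)\dd y .
\]
\begin{enumerate}
\item We have $\int_{\{p\ge\vartheta\}}|g|^2\le2\norm f_{L^2(E)}^{2\vartheta}\norm f_2^{2-2\vartheta}$.
\item Every segment of length $t$ parallel to $\omega$ meets $E\cap\{p<\vartheta\}$ in a set of length at most $2\pi\vartheta t$.
\item If $E$ is $(L,\gamma)$-thick, then $\{p\ge\gamma/2\}$ is $(L,\gamma/2)$-thick.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $x$, the function $F(z)=\frac1{2\pi}\int\e^{ix\cdot\xi+iz(R'-\omega\cdot\xi)}\widehat f(\xi)\dd\xi$ is entire, and bounded in the upper half-plane. Moreover $F(it)=g(x)$, and $|F(y)|=|f(x-y\omega)|$ for real $y$. By subharmonicity,
\[
 \log|g(x)|^2\le\int\log|f(x-y\omega)|^2P_t(y)\dd y .
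\]
Let $0<\eta\le1$ and $\Phi=|f|^2(1+\eta^{-1}\ind_E)$. Then $\log|f|^2\le\log\Phi+\ind_E\log\eta$. Concavity of the logarithm gives
\[
 |g(x)|^2\le\eta^{p(x)}\int\Phi(x-y\omega)P_t(y)\dd y .
\]
Integrate over $\{p\ge\vartheta\}$ and let $\eta$ tend to $\norm f_{L^2(E)}^2/\norm f_2^2$. This proves (1).

If a segment as in (2) contains a point where $p<\vartheta$, then its intersection with $E$ has length less than $2\pi\vartheta t$, because $P_t\ge1/(2\pi t)$ on $[-t,t]$. Part (3) holds because $0\le p\le1$ and $p$ has mean at least $\gamma$ on each square $x+[0,L]^2$.
\end{proof}

\section{A uniform local \texorpdfstring{$L^4$}{L4} estimate}\label{sec:local}
Call $(\sigma,\ell)$ \emph{dyadic} if $\ell\le\Lambda$ and $\ell|\sigma|\in\{1,2,4,\dots\}$. For such a pair, let $Z(\sigma,\ell)$ be the least constant such that, for all $v$,
\[
 \bigl[|v_\sigma|^2\bigr]_{Q(\sigma,\ell)}\le Z(\sigma,\ell)\norm{v_\sigma}_2^2 .
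\]

\begin{proposition}\label{prop:L4}
If $(\sigma,\ell)$ is dyadic and $\ell\le\Lambda^{1/2}$, then $Z(\sigma,\ell)\le C_\eps$.
\end{proposition}

\subsection{Local masses and Whitney pairs}
Fix a dyadic pair $(\sigma,\ell)$. Bisect $\sigma$ repeatedly, down to arcs $\theta$ of length $1/\ell$. Let $w_\theta$ be the multiple of $\langle x\rangle_{Q(\theta,\ell)}^{-10}$ with integral one. For an arc $\tau$ that is a union of arcs $\theta$, put
\[
 r_\theta=|v_\theta|^2*w_\theta,\qquad m_\tau=\sum_{\theta\subset\tau}r_\theta .
\]
Since $\ell\le\Lambda$, the set $S_\theta$ lies in a translate of $CQ(\theta,\ell)^*$. So $v_\theta$ is reproduced by convolution with a modulated Schwartz kernel adapted to $Q(\theta,\ell)$, and
\begin{equation}\label{eq:locconst}
 |v_\theta|^2\lesssim r_\theta .
\end{equation}
Also $\int m_\tau=\norm{v_\tau}_2^2$. By \eqref{eq:incl}, $m_\tau$ is $Q(\tau,\ell)$-moderate unless $v_\tau=0$; terms that vanish identically are omitted below.

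By Cauchy--Schwarz, $|v_\sigma|^2\lesssim\ell|\sigma|\,m_\sigma$. Lemma~\ref{lem:weights}(1) therefore gives the trivial bound
\begin{equation}\label{eq:trivial}
 Z(\sigma,\ell)\lesssim\ell|\sigma| .
\end{equation}
Consequently, for fixed $R$, the following quantity is finite:
\[
 Z_*=\sup\{Z(\sigma,\ell):\ (\sigma,\ell)\text{ dyadic},\ \ell^2|\sigma|\le\Lambda\}.
\]

Two arcs of the same generation are \emph{adjacent} if they are equal or share an endpoint. A \emph{Whitney pair} $P=(\tau,\tau')$ of \emph{size} $d$ consists of two non-adjacent arcs of length $d\ge1/\ell$ whose parents are adjacent. Let $\overline P$ be the smallest arc containing both, so that $|\overline P|\le4d$. Put
\[
 b_P=v_\tau\overline{v_{\tau'}},\qquad Q_P=Q(\overline P,\ell).
\]
Each non-adjacent pair $(\theta,\theta')$ lies in exactly one Whitney pair. With \eqref{eq:locconst}, this gives
\begin{equation}\label{eq:whitney}
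 |v_\sigma|^2=\sum_Pb_P+O(m_\sigma).
\end{equation}

\begin{lemma}\label{lem:pairs}
\begin{enumerate}
\item If $W$ is $Q_P$-moderate, then $\int W|b_P|^2\lesssim\int Wm_\tau m_{\tau'}$.
\item Let $\mathcal P$ be a family of Whitney pairs inside an arc $\sigma'$ that is a union of arcs $\theta$. For every nonincreasing $g\ge0$, pointwise,
\[
 \sum_{P\in\mathcal P}m_\tau m_{\tau'}\,g(m_{\overline P})\le2m_{\sigma'}\int_0^{m_{\sigma'}}g(y)\dd y .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $b_P=\sum v_\theta\overline{v_{\theta'}}$, with $\theta\subset\tau$ and $\theta'\subset\tau'$. Suppose that $k=\xi-\xi'$ with $\xi\in S_\theta+Q_P^*$ and $\xi'\in S_{\theta'}$. By \eqref{eq:fatten}, $|k|\ge d/2$, and $\xi,\xi'$ lie within $h\lesssim d/(\ell R)$ of the circle. By Lemma~\ref{lem:geom}, $k$ determines $\xi$ and $\xi'$ up to $O(1/\ell)$. So it determines $(\theta,\theta')$ up to $O(1)$ choices. Now apply Lemma~\ref{lem:weights}(4) and \eqref{eq:locconst}.

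(2) Expand $m_\tau m_{\tau'}=\sum r_\theta r_{\theta'}$ and fix $\theta$. List the arcs $\theta'\subset\sigma'$ on one side of $\theta$ by increasing distance, and let $0=y_0\le y_1\le\cdots$ be the partial sums of the $r_{\theta'}$. If $P$ contains $\theta$ and the $j$-th arc, then $m_{\overline P}\ge y_j$. Finally, $\sum_j(y_j-y_{j-1})g(y_j)\le\int_0^{m_{\sigma'}}g$.
\end{proof}

\subsection{Pairs in a limited range of sizes}
\begin{lemma}\label{lem:group}
Let $K\ge2$ be a power of two with $K^2\ell\le\Lambda$. Let $\sigma'\subset\sigma$ be an arc that is a union of arcs $\theta$. Let $\mathcal P$ be a family of Whitney pairs inside $\sigma'$, all of size at least $|\sigma'|/(2K)$. Then
\[
 \Bigl[\sum_{P\in\mathcal P}b_P\Bigr]_{Q(\sigma',\ell)}\lesssim\bigl(\log(2+Z_*)\bigr)^{1/2}\norm{v_{\sigma'}}_2^2 .
\]
\end{lemma}
\begin{proof}
Normalize $\norm{v_{\sigma'}}_2=1$. Write $m=m_{\sigma'}$, $Q=Q(\sigma',\ell)$ and $Q'=Q(\sigma',K\ell)$. By \eqref{eq:incl}, the rectangles $Q$ and $Q_P$, $P\in\mathcal P$, lie in $CQ'$.

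\step{Step 1. A slowly varying comparison weight.}
Each $(\theta,K\ell)$ is dyadic, and $(K\ell)^2|\theta|=K^2\ell\le\Lambda$. So it is one of the pairs in the definition of $Z_*$. Minkowski's inequality, \eqref{eq:incl} and Lemma~\ref{lem:weights}(3) give
\[
 [m]_{Q'}\le\sum_{\theta\subset\sigma'}[r_\theta]_{Q'}\lesssim\sum_{\theta\subset\sigma'}\bigl[|v_\theta|^2\bigr]_{Q(\theta,K\ell)}\le Z_* .
\]
Take the weight $W$ given by Lemma~\ref{lem:weights}(2) for $m$ and $Q'$, and put $M=W/(1+Z_*)$. Then $M$ is $Q'$-moderate, $\int M\lesssim1$, and $\int m^2/M\lesssim(1+Z_*)^2$. Since $m\dd x$ is a probability measure, concavity gives
\begin{equation}\label{eq:entropy}
 \int m\log(1+m/M)\lesssim\log(2+Z_*).
\end{equation}
Define
\[
 a_P=|Q_P|^{-1}\frac M{M+m_{\overline P}}*\psi_{Q_P}.
\]
This function has spectrum in $Q_P^*$. Both $M$ and $m_{\overline P}$ are $Q_P$-moderate, so \eqref{eq:smooth} gives
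\[
 a_P\approx\frac M{M+m_{\overline P}},\qquad 1-a_P\approx\frac{m_{\overline P}}{M+m_{\overline P}}.
\]
Split $\sum_{\mathcal P}b_P=B_1+B_2$, where $B_1=\sum_{\mathcal P}a_Pb_P$.

\step{Step 2. Pairs of small mass.}
Let $P$ have size $d$. A point $k$ of $S_\tau-S_{\tau'}+Q_P^*+Q'^*$ satisfies $|k|\approx d$. By \eqref{eq:fatten} and $|\sigma'|\le2Kd$, it is a difference $\xi-\xi'$ of points that lie within $O(d/(\ell R))$ of the circle, with $\xi$ within $O(1/\ell)$ of $\tau$. By Lemma~\ref{lem:geom}, $k$ determines $P$ up to $O(1)$ choices. Apply Lemma~\ref{lem:weights}(4) with the $Q'$-moderate weight $1/M$, and then both parts of Lemma~\ref{lem:pairs}:
\[
 \int\frac{|B_1|^2}M\lesssim\sum_P\int\frac{a_P^2|b_P|^2}M\lesssim\sum_P\int\frac{M\,m_\tau m_{\tau'}}{(M+m_{\overline P})^2}\le2\int m=2 .
\]
Lemma~\ref{lem:weights}(1) gives $[B_1]_Q\lesssim1$.

\step{Step 3. Pairs of large mass.}
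Let $B_{2,d}$ be the part of $B_2$ coming from pairs of size $d$. Its spectrum, enlarged by $Q^*$, lies in $\{|k|\approx d\}$. As $1/m$ is $Q$-moderate, Lemma~\ref{lem:weights}(4) gives
\[
 \int\frac{|B_2|^2}m\lesssim\sum_d\int\frac{|B_{2,d}|^2}m .
\]
For fixed $d$ the arcs $\overline P$ have bounded overlap, so the sum of the $m_{\overline P}$ is $O(m)$. By Cauchy--Schwarz, with sums over the pairs of size $d$,
\[
 \frac{|B_{2,d}|^2}m\lesssim\sum_P\frac{(1-a_P)^2|b_P|^2}{m_{\overline P}}\lesssim\sum_P\frac{|b_P|^2}{M+m_{\overline P}} .
\]
Both parts of Lemma~\ref{lem:pairs} now yield
\[
 \int\frac{|B_2|^2}m\lesssim\sum_{P\in\mathcal P}\int\frac{m_\tau m_{\tau'}}{M+m_{\overline P}}\le2\int m\log(1+m/M).
\]
By \eqref{eq:entropy} and Lemma~\ref{lem:weights}(1), $[B_2]_Q\lesssim(\log(2+Z_*))^{1/2}$.
\end{proof}

\subsection{Completion of the local estimate}
\begin{proof}[Proof of Proposition~\ref{prop:L4}]
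Let $(\sigma,\ell)$ be dyadic, and let $K\ge2$ be a power of two with $K^2\ell\le\Lambda$. Put $D_j=|\sigma|K^{-j}$. Group the Whitney pairs according to the range $D_j/K\le d<D_j$ containing their size. There are at most $1+\log(\ell|\sigma|)/\log K$ groups.

A pair in group $0$ lies in $\sigma'=\sigma$. A pair in group $j\ge1$ lies in the union $\sigma'$ of two consecutive arcs of length $D_j$ from the subdivision. For fixed $j$, these arcs $\sigma'$ cover each point at most twice. Assign each pair to one such $\sigma'$. Then \eqref{eq:whitney}, Lemma~\ref{lem:group}, \eqref{eq:incl} and Lemma~\ref{lem:weights} give
\begin{equation}\label{eq:self}
 Z(\sigma,\ell)\lesssim\Bigl(1+\frac{\log(\ell|\sigma|)}{\log K}\Bigr)\bigl(\log(2+Z_*)\bigr)^{1/2}.
\end{equation}

Suppose first that $\ell^2|\sigma|\le\Lambda$ and $\ell|\sigma|=2^a$. If $a\le1$, use \eqref{eq:trivial}. If $a\ge2$, then $K=2^{\lfloor a/2\rfloor}$ is allowed, and the first factor in \eqref{eq:self} is at most $4$. Taking the supremum, we get $Z_*\lesssim(\log(2+Z_*))^{1/2}$. Since $Z_*$ is finite, $Z_*\lesssim1$.

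Now suppose that $\ell\le\Lambda^{1/2}$. Choose $K$ with $\Lambda^{1/4}/2<K\le\Lambda^{1/4}$. As $\ell|\sigma|\le R^2$, the estimate \eqref{eq:self} gives $Z(\sigma,\ell)\lesssim1/\eps$.
\end{proof}

\section{The global spectral inequality}\label{sec:global}
\subsection{A selection lemma}
The number of centers and scales in the next lemma does not depend on $K$.

\begin{lemma}\label{lem:select}
Let $\mu$ be a probability measure on $\{1,\dots,K\}$, and let $0<\delta<1$. There is a set $\mathcal F\subset\{1,\dots,K\}\times[0,\infty)$, with at most $\delta^{-3}$ elements, that has the following property. For all pairs $a\ne b$ outside a set of $\mu\otimes\mu$-measure at most $5\delta$, some $(z,\rho)\in\mathcal F$ satisfies, after possibly exchanging $a$ and $b$,
\begin{equation}\label{eq:split}
 |z-a|\le\tfrac25|a-b|,\qquad |z-b|\ge\tfrac35|a-b|,\qquad |z-a|\le\rho\le|z-b| .
\end{equation}
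\end{lemma}
\begin{proof}
Scan the points from left to right, and select a point whenever the mass accumulated since the last selection reaches $\delta$. This gives a set $X$ of at most $1/\delta$ points such that every interval disjoint from $X$ has measure at most $\delta$.

Call a pair $a<b$ \emph{bad} if $X\cap[a,b]$ lies in the open middle fifth of $[a,b]$. Fix $a$. The points $b$ with $X\cap[a,b]=\varnothing$ have measure at most $\delta$. Let $b_1\le b_2$ be two of the other bad points, and let $z$ be the first point of $X$ in $[a,\infty)$. Every $z'\in X\cap[a,b_2]$ satisfies
\[
 z'-a<\tfrac35(b_2-a)<\tfrac32(z-a)<\tfrac9{10}(b_1-a).
\]
So $[b_1,b_2]$ is disjoint from $X$, and these bad points also have measure at most $\delta$. Counting both orders, the bad pairs have measure at most $4\delta$. For every other pair, some $z\in X$ satisfies the first two conditions in \eqref{eq:split}.

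For each $z\in X$, apply the same scan, with $\delta^2$ in place of $\delta$, to the distribution of $|z-a|$ under $\mu$. It gives a set $X_z$ of at most $\delta^{-2}$ radii. The pairs for which the closed interval between $|z-a|$ and $|z-b|$ misses $X_z$ have measure at most $\delta^2$. The union over $z\in X$ has measure at most $\delta$. Take $\mathcal F=\{(z,\rho):z\in X,\ \rho\in X_z\}$.
\end{proof}

\subsection{Passage to shorter arcs}
Fix a Borel set $E$, which need not be thick. For $0<D\le R/10$, let $c(D)$ be the infimum of $\norm v_{L^2(E)}^2$ over all unit vectors $v$ with spectrum in some $S_\sigma$, $|\sigma|\le D$.

\begin{proposition}\label{prop:step}
For every $\kappa>0$ there are $\eta>0$ and $R_0$, depending only on $\kappa$ and $\eps$, such that for $R\ge R_0$ and $1\le D\le R/10$,
\[
 c(D\Lambda^{-1/10})\ge\kappa\quad\Longrightarrow\quad c(D)\ge\eta .
\]
\end{proposition}
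\begin{proof}
Let $v$ be a unit vector with spectrum in $S_\sigma$, where $|\sigma|=D$. We shall choose, in this order, a small $\delta>0$, a large integer $A$, a small $\vartheta>0$, and $R_0$.

\step{Step 1. Localization.}
Let $K$ be a power of two with $\Lambda^{1/5}/2<K\le\Lambda^{1/5}$. Divide $\sigma$ into consecutive arcs $\tau_1,\dots,\tau_K$ of length $d=D/K$. Choose $\ell\in(\Lambda^{1/2}/2,\Lambda^{1/2}]$ so that $\ell d$ is a power of two. For large $R$,
\begin{equation}\label{eq:room}
 \ell d\ge1,\qquad K^2\le\ell D .
\end{equation}
Let $Q=Q(\sigma,\ell)$, with tiling $x_\nu+Q$. Put $\psi_\nu=\psi_Q(\cdot-x_\nu)$ and $w_\nu=\langle\cdot-x_\nu\rangle_Q^{-10}$. Then $\sum_\nu\psi_\nu^2\approx\sum_\nu w_\nu\psi_\nu^2\approx1$. Suppressing the index $\nu$ on the functions, define
\[
 f=\psi_\nu v,\qquad f_i=\psi_\nu v_{\tau_i},\qquad \beta_{\nu,i}=\norm{f_i}_2^2+|Q|^{1/2}\norm{f_i}_4^2,\qquad\beta_\nu=\sum_i\beta_{\nu,i}.
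\]
By the decay of $\psi$, \eqref{eq:incl}, Lemma~\ref{lem:weights}(3) and Proposition~\ref{prop:L4},
\begin{equation}\label{eq:beta}
 \sum_\nu\beta_\nu\lesssim1+\sum_i\bigl[|v_{\tau_i}|^2\bigr]_{Q(\tau_i,\ell)}\le C_\eps .
\end{equation}
Let $\mu_\nu$ be the probability measure $\beta_{\nu,i}/\beta_\nu$ on $\{1,\dots,K\}$. By \eqref{eq:fatten}, the spectrum of $f_i$ lies within $O(d)$ of $\tau_i$, and within $h$ of the circle, where $h\lesssim D/(\ell R)$. These spectra have bounded overlap, so $\norm f_2^2\lesssim\beta_\nu$.

\step{Step 2. Quadratic expressions.}
For a kernel $k(i,j)$, put $T_\nu[k]=\sum_{i,j}k(i,j)f_i\overline{f_j}$. If $|i-j|\ge2$, each point of the spectrum of $f_i\overline{f_j}$ has modulus at least $d/2$. By \eqref{eq:room}, $Rh/d\lesssim K/\ell\le d$. So Lemma~\ref{lem:geom} shows that these spectra have bounded overlap. Use Plancherel's theorem for these terms, the triangle inequality for the others, and $\norm{f_i\overline{f_j}}_2^2\le|Q|^{-1}\beta_{\nu,i}\beta_{\nu,j}$. We obtain
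\begin{equation}\label{eq:quad}
 \int w_\nu|T_\nu[k]|\lesssim|Q|^{1/2}\norm{T_\nu[k]}_2\lesssim\beta_\nu\Bigl(\max_{|i-j|\le1}|k(i,j)|+\norm k_{L^2(\mu_\nu\otimes\mu_\nu)}\Bigr).
\end{equation}

The ranges $[A^{q-1},A^q)$, $1\le q\le\lceil1/\delta\rceil$, are disjoint. Hence one of the numbers $N=A^q$ satisfies
\begin{equation}\label{eq:gap}
 \sum_\nu\beta_\nu\pi_\nu\le\delta\sum_\nu\beta_\nu,\qquad \pi_\nu=(\mu_\nu\otimes\mu_\nu)\{N/A\le|i-j|<N\}.
\end{equation}
For large $R$ we have $Nd\le D\Lambda^{-1/10}$.

Let $k_0(i,j)=(1-|i-j|/N)_+$. For a block $I$ of $N$ consecutive integers, let $v_I$ be the sum of the $v_{\tau_i}$ with $i\in I\cap[1,K]$. Then
\[
 T_\nu[k_0]=\psi_\nu^2\,N^{-1}\sum_I|v_I|^2,\qquad\sum_I\norm{v_I}_2^2=N .
\]
The hypothesis applies to each $v_I$. Therefore
\begin{equation}\label{eq:lower}
 \kappa\lesssim\sum_\nu\int_Ew_\nu T_\nu[k_0].
\end{equation}

\step{Step 3. A kernel made of Gaussians.}
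Fix $\nu$ and apply Lemma~\ref{lem:select} to $\mu_\nu$. Replace each $\rho$ by $\max(\rho,N/2)$. This preserves \eqref{eq:split} whenever $|a-b|\ge N$. Let $\omega_i$ be the unit vector pointing to the midpoint of $\tau_i$. For $(z,\rho)\in\mathcal F$, define
\[
 G(i)=\exp\bigl(-t_GR(1-\omega_z\cdot\omega_i)\bigr),\qquad t_G=\frac R{(\rho d)^2}.
\]
The angle between $\omega_z$ and $\omega_i$ is $|i-z|d/R\le1/10$. So $-\log G(i)$ lies between $0.495$ and $0.5$ times $(i-z)^2/\rho^2$. Under \eqref{eq:split}, it follows that $G(a)\ge\e^{-1/2}$ and $G(b)/G(a)\le\e^{-0.495+2/9}$. Hence $G(a)-G(b)\ge1/10$. Also $|G(i)-G(j)|\lesssim|i-j|/N$ for all $i,j$.

Let $n$ be the least integer with $0.99^n\le\delta$, and put
\[
 k_\nu(i,j)=\prod_{G}\bigl(1-(G(i)-G(j))^2\bigr)^n\in[0,1],
\]
the product being over the at most $\delta^{-3}$ Gaussians just defined. If $|i-j|\le N/A$, which includes the case $|i-j|\le1$, then $|k_\nu-k_0|\le C_\delta/A$. If $|i-j|\ge N$, then $k_0=0$, and $k_\nu\le\delta$ outside a set of pairs of measure at most $5\delta$. By \eqref{eq:beta}, \eqref{eq:quad}, \eqref{eq:gap} and Cauchy--Schwarz,
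\begin{equation}\label{eq:compare}
 \sum_\nu\int w_\nu\bigl|T_\nu[k_\nu]-T_\nu[k_0]\bigr|\le C_\eps\bigl(\delta^{1/2}+C_\delta/A\bigr).
\end{equation}

\step{Step 4. Products of Gaussians are small on $E$.}
Let $\Gamma$ be a product of at most $2n\delta^{-3}$ of the functions $G$, repetitions being allowed. Put $f^\Gamma=\sum_i\Gamma(i)f_i$. We claim that
\begin{equation}\label{eq:monomial}
 \int_Ew_\nu|f^\Gamma|^2\lesssim\bigl(\vartheta^{1/2}+C_\delta/A\bigr)\beta_\nu+\norm f_{L^2(E)}^{2\vartheta}\beta_\nu^{1-\vartheta}.
\end{equation}
This is clear for the empty product. Otherwise write $\sum t_G\omega_z=t\omega$, where the sum runs over the factors and $|\omega|=1$. Then $\omega$ points into $\sigma$, and
\[
 \Gamma(i)=c_\Gamma\exp\bigl(-tR(1-\omega\cdot\omega_i)\bigr),\qquad 0<c_\Gamma\le1 .
\]
By $\rho\ge N/2$, $N\ge A$ and \eqref{eq:room},
\[
 t\le\frac{C_\delta R}{(Ad)^2}\le\frac{C_\delta}{A^2}\,\frac{\ell R}D .
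\]
In particular $th\le C_\delta/A^2$. We take $A$ so large that $th\le1$ and $t\le\ell R/D$.

Let $g$ and $p$ be given by Lemma~\ref{lem:jensen} for $f$, $\omega$, $t$ and $R'=R+h$. For $\xi$ in the spectrum of $f_i$,
\[
 t(R'-\omega\cdot\xi)=tR\Bigl(1-\omega\cdot\frac\xi{|\xi|}\Bigr)+O(th),
\]
and the angle between $\xi$ and $\omega_i$ is $O(d/R)$. The function $y\mapsto\e^{-tR(1-\cos y)}$ has Lipschitz constant $O(\sqrt{tR})$ on $[-1,1]$, and $\sqrt{tR}\,d/R\le C_\delta/A$. So $c_\Gamma\e^{-t(R'-\omega\cdot\xi)}$ differs from $\Gamma(i)$ by at most $C_\delta/A$ on the spectrum of $f_i$. Thus
\[
 \norm{f^\Gamma-c_\Gamma g}_2^2\le C_\delta A^{-2}\beta_\nu .
\]
With Lemma~\ref{lem:jensen}(1), this bounds the integral in \eqref{eq:monomial} over $\{p\ge\vartheta\}$.

It remains to treat $E'=E\cap\{p<\vartheta\}$. Since $t\le\ell R/D$ and $\omega$ points into $\sigma$, the weight $w_\nu$ varies by a bounded factor on each segment of length $t$ parallel to $\omega$. Lemma~\ref{lem:jensen}(2) and Fubini's theorem give $\int_{E'}w_\nu^2\lesssim\vartheta|Q|$. By \eqref{eq:quad} for the kernel $\Gamma(i)\Gamma(j)$, we have $\norm{f^\Gamma}_4^2\lesssim|Q|^{-1/2}\beta_\nu$. Cauchy--Schwarz now gives $\int_{E'}w_\nu|f^\Gamma|^2\lesssim\vartheta^{1/2}\beta_\nu$. This proves \eqref{eq:monomial}.

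\step{Step 5. Combination.}
Expanding $k_\nu$ expresses $T_\nu[k_\nu]$ as a linear combination of products $f^\Gamma\overline{f^{\Gamma'}}$. The sum of the absolute values of the coefficients is at most $C_\delta$. Apply \eqref{eq:monomial} and sum over $\nu$, using H\"older's inequality, \eqref{eq:beta} and $\sum_\nu\norm{\psi_\nu v}_{L^2(E)}^2\lesssim\norm v_{L^2(E)}^2$. Together with \eqref{eq:lower} and \eqref{eq:compare}, this gives
\[
 \kappa\le C_\eps\Bigl(\delta^{1/2}+C_\delta\bigl(A^{-1}+\vartheta^{1/2}+\norm v_{L^2(E)}^{2\vartheta}\bigr)\Bigr).
\]
Choose $\delta$, and then $A$ and $\vartheta$, so that the terms not containing $v$ add up to at most $\kappa/2$. The remaining inequality is a positive lower bound for $\norm v_{L^2(E)}$ that depends only on $\kappa$ and $\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:annulus}}
By \eqref{eq:LS}, we may assume that $R$ is larger than any given function of $\eps,L,\gamma$.

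\step{Step 1. Arcs of length $R/10$.}
Consider any $(L,\gamma/2)$-thick set. By \eqref{eq:LS}, its constant $c(1)$ is bounded below in terms of $L$ and $\gamma$. Since $\Lambda^{1/10}=R^{\eps/20}$, at most $\lceil20/\eps\rceil$ applications of Proposition~\ref{prop:step} give
\[
 c(R/10)\ge c_*=c_*(\eps,L,\gamma)\in(0,1].
\]

\step{Step 2. The whole circle.}
Let $E$ be $(L,\gamma)$-thick and $\norm v_2=1$. Let $1\le A\le R^2$. Apply Lemma~\ref{lem:jensen} to $v$, with $R'=R+R^{-1}$, $t=A/R$ and $\vartheta=\gamma/2$. On $\mathcal A_{R,\eps}$, the multiplier is comparable to $\exp(-A(1-\omega\cdot\xi/|\xi|))$. Averaging over $\omega$ shows that some $\omega$ gives $\norm g_2^2\gtrsim A^{-1/2}$.

Let $\sigma$ be the arc of length $R/10$ centered at $R\omega$. Then $\norm{g-g_\sigma}_2^2\lesssim\e^{-A/1000}$. By Lemma~\ref{lem:jensen}(3), Step~1 applies to $g_\sigma$ and the set $\{p\ge\gamma/2\}$. With Lemma~\ref{lem:jensen}(1), we get
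\[
 c_*A^{-1/2}\lesssim\int_{\{p\ge\gamma/2\}}|g|^2+\e^{-A/1000}\lesssim\norm v_{L^2(E)}^{\gamma}+\e^{-A/1000}.
\]
Fix $A$ large, depending on $c_*$, and absorb the last term. This proves \eqref{eq:annulus}.\qed

\section{Observability in an arbitrary positive time}\label{sec:time}
The next lemma is a variant of the time Fourier transform argument of \cite{BZ04,Miller}, which is also used in \cite{CLL}.

\begin{lemma}\label{lem:time}
Let $H$ be self-adjoint. Suppose that for some $C_0\ge1$ and $b>0$:
\begin{enumerate}
\item $\norm v_2^2\le C_0\e^{C_0\sqrt\lambda}\norm v_{L^2(E)}^2$ for $\lambda\ge1$ and $v\in\Ran\ind_{(-\infty,\lambda]}(H)$;
\item $\norm v_2^2\le C_0\norm v_{L^2(E)}^2$ for $\lambda\ge C_0$ and $v\in\Ran\ind_{[\lambda-\lambda^b,\lambda+\lambda^b]}(H)$.
\end{enumerate}
Then \eqref{eq:obs} holds for every $T>0$, with a constant depending only on $C_0,b,T$.
\end{lemma}
\begin{proof}
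Take a nonzero Gevrey function $\chi\in C_c^\infty(0,T)$ of order $3/2$, and put $\varphi(y)=\int\chi(t)\e^{ity}\dd t$. Then $|\varphi(y)|\le C_T\e^{-c_T|y|^{2/3}}$. Normalize so that $\int|\varphi|^2=1$. Define
\[
 f_\lambda=\varphi(\lambda-H)f=\int\chi(t)\e^{it\lambda}\e^{-itH}f\dd t .
\]
By the spectral theorem and Plancherel's theorem,
\[
 \int\norm{f_\lambda}_2^2\dd\lambda=\norm f_2^2,\qquad
 \int\norm{f_\lambda}_{L^2(E)}^2\dd\lambda=2\pi\int|\chi|^2\norm{\e^{-itH}f}_{L^2(E)}^2\dd t .
\]
Let $\lambda_1\ge C_0$ and $C_1=C_0\e^{C_0\sqrt{2\lambda_1}}$. For $\lambda\le\lambda_1$, let $\Pi_\lambda=\ind_{(-\infty,2\lambda_1]}(H)$ and $C_\lambda'=C_1$. For $\lambda>\lambda_1$, let $\Pi_\lambda$ be the projection in (2) and $C_\lambda'=C_0$. In both cases,
\[
 \norm{f_\lambda}_2^2\le2C_\lambda'\norm{f_\lambda}_{L^2(E)}^2+3C_\lambda'\norm{(1-\Pi_\lambda)f_\lambda}_2^2 .
\]
The integral of the last term over $\lambda$ is at most
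\[
 3\Bigl(C_1\int_{|y|\ge\lambda_1}|\varphi|^2+C_0\int_{|y|\ge\lambda_1^b}|\varphi|^2\Bigr)\norm f_2^2 .
\]
Since $2/3>1/2$, this is at most $\frac12\norm f_2^2$ for large $\lambda_1$. Absorbing it proves \eqref{eq:obs}.
\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem~\ref{thm:main}]
Hypothesis (1) of Lemma~\ref{lem:time} follows from \eqref{eq:LS}, since $\lambda^{1/(2s)}\le\sqrt\lambda$. Put $b=(s-1)/(2s)$ and $R=\lambda^{1/(2s)}$. If $\bigl||\xi|^{2s}-\lambda\bigr|\le\lambda^b$, then
\[
 \bigl||\xi|-R\bigr|\le R^{1-2s}\lambda^b=R^{-1-(s-1)} .
\]
So hypothesis (2) follows from Theorem~\ref{thm:annulus} with $\eps=\min(s-1,1)$. All constants depend only on $s,L,\gamma$.
\end{proof}

\section{Necessity of thickness}\label{sec:nec}
The implication $(2)\Rightarrow(3)$ is immediate. The implication $(3)\Rightarrow(1)$ is known \cite{MPS}, and we recall the argument.

Suppose that $E$ is not thick. For each integer $k\ge1$ there is a square of side $k$, with center $x_k$, that meets $E$ in measure less than $1/k$. Take $\phi\ne0$ with $\widehat\phi\in C_c^\infty(\R^2\setminus\{0\})$. Then $|\e^{-itH_s}\phi(x)|^2\le C\langle x\rangle^{-3}$ for $0\le t\le T$, with $C$ depending on $\phi,s,T$. For $f=\phi(\cdot-x_k)$, the integral in \eqref{eq:obs} therefore tends to zero as $k\to\infty$, while $\norm f_2$ is fixed. This completes the proof of Theorem~\ref{thm:main}.\qed

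\section{Consequences and examples}\label{sec:cons}
\subsection{The Schr\"odinger equation with a bounded potential}
We use the spectral inequality of Le Balc'h--Martin \cite{LBM25}. It states that if $V$ is real and bounded and $E$ is thick, then hypothesis (1) of Lemma~\ref{lem:time} holds for $-\Delta+V$, with some $C_0$.

\begin{proof}[Proof of Theorem~\ref{thm:schr}]
\step{Step 1. Thickness at a constant scale.}
Let $S$ be a square of side $\rho$ on which $L\langle x\rangle^{-\alpha}\le\rho/4$. The discs in \eqref{eq:decaying} whose centers lie in the concentric square of side $\rho/2$ are contained in $S$. Vitali's covering lemma gives $|E\cap S|\ge\gamma|S|/100$. Taking $\rho=4L$ shows that $E$ is thick, so hypothesis (1) of Lemma~\ref{lem:time} holds.

Let $a=\frac12\min(\alpha,1)$ and $R\ge1$. Taking $\rho=R^{-a}$ shows that $E\cup B$ is $(R^{-a},\gamma/100)$-thick, where $B=B(0,CR^{1/2})$ and $C=C(\alpha,L)$.

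\step{Step 2. The free operator.}
Let $v$ have spectrum in $\{\bigl||\xi|-R\bigr|\le h\}$, where $h=R^{a/2-1}$. The change of variables $x=R^{-a}y$ makes $E\cup B$ a $(1,\gamma/100)$-thick set. It turns the annulus into one of radius $R^{1-a}$ and half-width $R^{-1-a/2}\le(R^{1-a})^{-1-a}$. Theorem~\ref{thm:annulus} with $\eps=a$ gives
\[
 \norm v_2\le C\norm v_{L^2(E\cup B)},
\]
with $C$ independent of $R$.

For large $R$, split the annulus into four sectors, each of which meets the lines parallel to one coordinate axis in sets of length $O(h)$. If this axis is the first one, Cauchy--Schwarz in $\xi_1$ and Plancherel's theorem in $\xi_2$ show that the corresponding piece $v'$ satisfies
\[
 \sup_{x_1}\int|v'(x_1,x_2)|^2\dd x_2\lesssim h\norm v_2^2 .
\]
Hence $\norm v_{L^2(B)}^2\le CR^{1/2}h\norm v_2^2\le CR^{-1/4}\norm v_2^2$. For large $R$ this term is absorbed, and $\norm v_2\le C\norm v_{L^2(E)}$. In particular, this holds when $\lambda=R^2$ and $v$ has spectrum in $\{\bigl||\xi|^2-\lambda\bigr|\le\lambda^{a/4}\}$.

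\step{Step 3. The potential.}
Let $b=a/8$ and $v\in\Ran\ind_{[\lambda-\lambda^b,\lambda+\lambda^b]}(-\Delta+V)$. Then
\[
 \norm{(-\Delta-\lambda)v}_2\le(\lambda^b+\norm V_\infty)\norm v_2 .
\]
So the part of $v$ with spectrum outside $\{\bigl||\xi|^2-\lambda\bigr|\le\lambda^{a/4}\}$ has norm $o(1)\norm v_2$ as $\lambda\to\infty$. Step~2 now gives hypothesis (2) of Lemma~\ref{lem:time}, and the theorem follows.
\end{proof}

\subsection{A resolvent estimate}
\begin{corollary}
Let $E\subset\R^2$ be $(L,\gamma)$-thick and $0<\eps\le1$. There is $C=C(\eps,L,\gamma)$ such that
\[
 \norm u_2\le C\norm u_{L^2(E)}+C\lambda^{\eps/2}\norm{(\Delta+\lambda)u}_2,\qquad\lambda\ge1,\quad u\in H^2(\R^2).
\]
\end{corollary}
\begin{proof}
Let $R=\sqrt\lambda$. Outside $\mathcal A_{R,\eps}$ we have $\bigl||\xi|^2-\lambda\bigr|\ge\lambda^{-\eps/2}$. Apply Theorem~\ref{thm:annulus} to the part of $u$ with spectrum in $\mathcal A_{R,\eps}$, and use the triangle inequality.
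\end{proof}

\subsection{Sharpness and the scope of the conclusion}
The following concentration on a missing line is standard; compare \cite{GK}.

\begin{example}\label{ex:strips}
The set $E=\{x:\operatorname{dist}(x_2,\Z)\ge1/4\}$ is thick. Let $0<\eps<1$, take $\phi\ne0$ with $\widehat\phi\in C_c^\infty(B(0,1))$, and put
\[
 v_R(x)=\e^{iRx_1}\phi(R^{\eps/2-1}x_1,\,R^{\eps/4}x_2).
\]
For large $R$, the spectrum of $v_R$ lies in $\{\bigl||\xi|-R\bigr|\le R^{-1+\eps}\}$. On the other hand, $\norm{v_R}_{L^2(E)}/\norm{v_R}_2\to0$. So \eqref{eq:annulus} fails for this width.

If $0<s<1$, choose $\eps<2-2s$. Then $\norm{(H_s-R^{2s})v_R}_2/\norm{v_R}_2\to0$. By Duhamel's formula, $E$ is not observable for $H_s$ at any time.
\end{example}

The hypothesis $\eps>0$ is used twice: in the last step of the proof of Proposition~\ref{prop:L4}, and in the number of applications of Proposition~\ref{prop:step}. At $\eps=0$, both would involve a number of scales that grows with $R$. The dimension is used in Lemma~\ref{lem:geom}, whose analogue fails for spheres in $\R^d$, $d\ge3$. The argument therefore does not decide whether every thick measurable set is observable for $s=1$, nor what happens in higher dimensions.

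\begin{thebibliography}{99}
\bibitem{BJ} N. Burq and R. Joly, \emph{Exponential decay for the damped wave equation in unbounded domains}, Commun. Contemp. Math. 18 (2016).
\bibitem{BZhu} N. Burq and H. Zhu, \emph{Observability of Schr\"odinger propagators on tori in rough settings}, arXiv:2509.23965.
\bibitem{BZ04} N. Burq and M. Zworski, \emph{Geometric control in the presence of a black box}, J. Amer. Math. Soc. 17 (2004), 443--471.
\bibitem{CLL} L. Chen, H. Liu and H. Liu, \emph{Observable sets for the Schr\"odinger equation with potential $|x|$}, arXiv:2610.09850.
\bibitem{Cor} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977), 1--22.
\bibitem{EV} M. Egidi and I. Veseli\'c, \emph{Sharp geometric condition for null-controllability of the heat equation on $\R^d$ and consistent estimates on the control cost}, Arch. Math. 111 (2018), 85--99.
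\bibitem{Fef} C. Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. 15 (1973), 44--52.
\bibitem{GJM} W. Green, B. Jaye and M. Mitkovski, \emph{Uncertainty principles associated to sets satisfying the geometric control condition}, arXiv:1912.05077.
\bibitem{GK} W. Green and P. Kleinhenz, \emph{Observability of Schr\"odinger equations in Euclidean space}, arXiv:2604.11695.
\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).
\bibitem{HJ} V. Havin and B. J\"oricke, \emph{The Uncertainty Principle in Harmonic Analysis}, Springer, 1994.
\bibitem{HWW22} S. Huang, G. Wang and M. Wang, \emph{Observable sets, potentials and Schr\"odinger equations}, Comm. Math. Phys. 395 (2022), 1297--1343.
\bibitem{HWW26} S. Huang, G. Wang and M. Wang, \emph{Quantitative observability for the Schr\"odinger equation with an anharmonic oscillator}, arXiv:2501.01258.
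\bibitem{Kov} O. Kovrijkine, \emph{Some results related to the Logvinenko--Sereda theorem}, Proc. Amer. Math. Soc. 129 (2001), 3037--3047.
\bibitem{LBM23} K. Le Balc'h and J. Martin, \emph{Observability estimates for the Schr\"odinger equation in the plane with periodic bounded potentials from measurable sets}, preprint, 2023.
\bibitem{LBM25} K. Le Balc'h and J. Martin, \emph{Quantitative propagation of smallness and spectral estimates for the Schr\"odinger operator}, J. Spectr. Theory (2025).
\bibitem{LBY} K. Le Balc'h and J. Yu, \emph{Application of uncertainty principles for decaying densities to the observability of the Schr\"odinger equation}, arXiv:2602.18371.
\bibitem{MPS} J. Martin and K. Pravda-Starov, \emph{Geometric conditions for the exact controllability of fractional free and harmonic Schr\"odinger equations}, J. Evol. Equ. 21 (2021), 1059--1087.
\bibitem{Miller} L. Miller, \emph{Controllability cost of conservative systems: resolvent condition and transmutation}, J. Funct. Anal. 218 (2005), 425--444.
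\bibitem{Naz} F. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994), 663--717.
\bibitem{SSY} P. Su, C. Sun and X. Yuan, \emph{Quantitative observability for one-dimensional Schr\"odinger equations with potentials}, J. Funct. Anal. 288 (2025).
\bibitem{Tau} M. T\"aufer, \emph{Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition}, ESAIM Control Optim. Calc. Var. 29 (2023).
\bibitem{Wang26} G. Wang, lecture at the International Congress of Mathematicians, 2026, as discussed in \cite{CLL}.
\bibitem{WWZ} G. Wang, M. Wang and Y. Zhang, \emph{Observability and unique continuation inequalities for the Schr\"odinger equation}, J. Eur. Math. Soc. 21 (2019), 3513--3572.
\bibitem{WWZZ} G. Wang, M. Wang, C. Zhang and Y. Zhang, \emph{Observable set, observability, interpolation inequality and spectral inequality for the heat equation in $\R^n$}, J. Math. Pures Appl. 126 (2019), 144--194.
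\bibitem{YW} Y. Wang, \emph{Observable sets for one-dimensional Schr\"odinger equations with subquadratic power potentials}, arXiv:2611.32222.
\bibitem{Wun} J. Wunsch, \emph{Periodic damping gives polynomial energy decay}, Math. Res. Lett. 24 (2017), 571--580.
\end{thebibliography}

\end{document}
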